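\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\qv}[1]{\langle #1\rangle}

\begin{document}

\title{$G$--Brownian Motion from a Single It\^{o} Equation and Related Non--Uniqueness in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract. }{\small We show that volatility uncertainty can be produced by a classical It\^{o} equation whose volatility is completely specified. In every dimension $d\geq2$ and for every sublinear generator $G$, we construct one locally uniformly elliptic Borel coefficient $a(t,x)$ such that the upper expectation over all weak solutions of $dX=a^{1/2}(t,X)dW$ converges, under diffusive scaling, to the $G$--expectation. For a periodic uniformly elliptic coefficient the limit always exists and is a $G_a$--expectation, and the generators $G_a$ are dense among all generators. In dimension one only linear limits occur. The construction starts from a negative answer to the problem of weak uniqueness for time--dependent uniformly elliptic equations in the plane. Uniqueness fails from every starting point, for a diagonal coefficient which takes three values.}

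\bigskip
\noindent\textbf{MSC 2020 Classification Numbers: }60H10, 60G65, 60J60, 60F17, 35K10, 35B27

\section{Introduction}

In 1942 It\^{o} \cite{Ito} showed how to build a diffusion from its local covariance $a(t,x)$ by solving
\begin{equation}
dX_t=a^{1/2}(t,X_t)\,dW_t,\qquad X_t\in\R^d. \label{SDE}
\end{equation}
In 1969 Stroock and Varadhan \cite{SV69} recast (\ref{SDE}) as a martingale problem and proved that a bounded, continuous and elliptic $a$ determines the law of $X$. In the same year Krylov \cite{Kr69} found that solutions exist when $a$ is only measurable, bounded and uniformly elliptic. Such a coefficient still determines the law if $d=1$, or if $d=2$ and $a$ does not depend on $t$ (see \cite{Kr69} and \cite[Exercises 7.3.3, 7.3.4]{SV}; other sufficient conditions are in \cite{BP}, \cite{Kr04}). In 1997 Nadirashvili \cite{Nad} gave a counterexample for $d\geq3$, which was developed further by Safonov \cite{Saf}. These results leave one case, that of time--dependent coefficients in the plane. To our knowledge it has remained open.

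A different theory begins by giving up the knowledge of the covariance. Peng \cite{Peng06}, \cite{Peng08} introduced the $G$--expectation and the $G$--Brownian motion through the equation $\partial_tu=G(D^2u)$, and developed their It\^{o} calculus without a reference probability. By \cite{DHP} (see also \cite{DM}), the $G$--expectation is the upper expectation over all martingales whose covariance stays in a convex set $\Sigma$. It is the limit in Peng's central limit theorem \cite{Peng19}, for which rates are given in \cite{Kr20} and \cite{Song}, and in the invariance principle of \cite{DNS}. In all these works uncertainty is a hypothesis: a family of possible covariances is put into the model at the start.

It is natural to ask whether $G$--Brownian motion can be derived from a model which contains no such family. In this paper we prove that it can, for every $G$, exactly when $d\geq2$. Let $\mathbb{E}^a$ be the upper expectation over all weak solutions of (\ref{SDE}) issued from the origin. For each $d\geq2$ and each monotone sublinear $G$ we construct one coefficient $a$, bounded and uniformly elliptic on bounded time intervals, such that
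\begin{equation}
\lim_{\lambda\to\infty}\mathbb{E}^a\big[\xi(\lambda^{-1/2}X_{\lambda\,\cdot})\big]=\mathbb{E}^G[\xi] \label{limit}
\end{equation}
for all bounded continuous functionals $\xi$ of the path (Theorem \ref{Thm-main}). If $a$ is periodic and uniformly elliptic, then (\ref{limit}) always holds with some generator $G_a$ (Theorem \ref{Thm-per}), and every $G$ is a limit of such generators (Theorem \ref{Thm-dense}). Thus the $G$--expectations are exactly what the non--uniqueness of (\ref{SDE}) can produce on large scales in periodic media, up to closure.

The case $d=2$ of these statements contains the solution of the uniqueness problem above, and we solve that problem first (Theorem \ref{Thm-plane}). The example is the fixed point of a substitution which arranges copies of a medium in layers, perpendicular in turn to $x_1$, to $x_2$ and to $t$. The substitution is a contraction in $L^1$, so it determines one coefficient. Its action on large--scale covariances has two stable regimes, one with fast motion along $x_1$ and one with fast motion along $x_2$. Each regime gives a solution of the same equation.

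The idea of obtaining non--uniqueness from homogenization at a cascade of scales is due to Nadirashvili and Safonov. Iterated laminates and self--similar media are standard tools in the theory of composites \cite{Milton}. For homogenization in nondivergence form see \cite{PV} and \cite{Evans}, and for the treatment of the set of all solutions as a control problem see \cite{Kr73} and \cite[Chapter 12]{SV}. The new points are the bistable substitution and the operations which turn one non--unique equation into an arbitrary $G$.

The paper is organized as follows. Section 2 sets up the expectation of an It\^{o} equation. Section 3 attaches a generator to each periodic equation, and Section 4 computes the generator of a layered medium. Section 5 contains the equation without uniqueness. In Section 6 we determine which generators can be approached, and in Section 7 we obtain $G$--Brownian motion as a limit. The Appendix recalls the proof of a stability property.

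\section{The expectation of an It\^{o} equation: a general framework}

Let $\Sym^d$ be the space of symmetric matrices, with $c:M=\mathrm{tr}(cM)$ and $|M|^2=M:M$, and let $\Sym^d_+$ be the cone of nonnegative ones. We write $X$ for the canonical process on $\Omega=C([0,\infty);\R^d)$ and $(\mathcal{F}_t)$ for its filtration.

\begin{definition}
A \textbf{coefficient} is a Borel map $a:[0,\infty)\times\R^d\to\Sym^d_+$. It is \textbf{$K$--elliptic} if $K^{-1}I\leq a\leq KI$, \textbf{elliptic} if this holds for some $K\geq1$, and \textbf{locally elliptic} if it is elliptic on each $[0,T]\times\R^d$. It is \textbf{periodic} if it has period one in $t$ and in each $x_i$. We denote by $\mathcal{A}_K$ the set of periodic $K$--elliptic coefficients, with the distance of $L^1([0,1]^{1+d})$.
\end{definition}

\begin{definition}
Let $a$ be locally elliptic. We denote by $\Sol(a;s,x)$ the set of probabilities on $\Omega$ under which $X_t=x$ for $t\leq s$, $X$ is a martingale, and $\qv{X}_t=\int_s^ta(r,X_r)dr$ for $t\geq s$. These are the laws of the weak solutions of (\ref{SDE}). We set
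\[
\mathbb{E}^a[\xi]=\sup_{P\in\Sol(a;0,0)}E_P[\xi],\qquad
V_T(a;s,x)=\Big\{\tfrac1TE_P[\qv{X}_{s+T}]:P\in\Sol(a;s,x)\Big\}.
\]
\end{definition}

The functional $\mathbb{E}^a$ is a sublinear expectation in the sense of \cite{Peng06}. It is linear if and only if the solution is unique in law. We use three classical facts on $K$--elliptic coefficients.

\medskip
\noindent\textbf{(S1) Existence and stability} (\cite[Chapter 2]{Kr80}; see the Appendix). The set $\Sol(a;s,x)$ is nonempty and convex, and does not change if $a$ is modified on a Lebesgue null set. If $a_n\to a$ a.e., $(s_n,x_n)\to(s,x)$ and $P_n\in\Sol(a_n;s_n,x_n)$, then $(P_n)$ is tight, with bounded moments of all orders, and its limit points lie in $\Sol(a;s,x)$.

\medskip
\noindent\textbf{(S2) Conditioning and pasting} (\cite[Sections 6.1, 6.2, 12.1]{SV}). Let $P\in\Sol(a;s,x)$ and let $\rho\geq s$ be a bounded stopping time. The conditional law of $X_{\cdot\vee\rho}$ given $\mathcal{F}_\rho$ belongs a.s. to $\Sol(a;\rho,X_\rho)$. Conversely, a solution up to time $\rho$ can be continued by any measurable choice of elements of $\Sol(a;\rho,X_\rho)$. By (S1), Borel choices $(s,x)\mapsto P_{s,x}\in\Sol(a;s,x)$ exist, and they can be taken to maximize a given continuous function of $P$.

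\medskip
\noindent\textbf{(S3) The Krylov--Safonov estimate} (\cite{KS}). There is $p=p(d,K)\in(0,1)$ with the following property. If $F\subset[s,s+1]\times(x+[0,1]^d)$ is compact and has measure at least $1/4$, then under every $P\in\Sol(a;s,x)$ the process $(t,X_t)$ hits $F$ with probability at least $p$.

\medskip
Since $E_P[\qv{X}_t]=E_P[(X_t-x)\otimes(X_t-x)]$, it follows from (S1) that $V_T(a;s,x)$ is compact and convex.

We also recall the $G$--expectation. Let $\mathcal{K}$ be the space of nonempty compact convex subsets of $\Sym^d_+$, with the Hausdorff distance $d_H$. By a \textbf{generator} we mean a monotone sublinear function $G:\Sym^d\to\R$. Generators correspond to sets $\Sigma\in\mathcal{K}$ through
\begin{equation}
G(M)=\tfrac12\max_{c\in\Sigma}c:M,\qquad d_H(\Sigma,\Sigma')=2\max_{|M|=1}|G(M)-G'(M)|. \label{support}
\end{equation}
Let $\mathcal{P}_\Sigma$ be the set of laws of continuous martingales issued from $0$ whose bracket is absolutely continuous, with derivative in $\Sigma$. By \cite{DHP} and \cite{DNS}, for bounded continuous $\xi$,
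\begin{equation}
\mathbb{E}^G[\xi]=\sup_{P\in\mathcal{P}_\Sigma}E_P[\xi]=\sup_bE\Big[\xi\Big(\int_0^\cdot b_t^{1/2}dW_t\Big)\Big], \label{repr}
\end{equation}
where $b$ runs over the $\Sigma$--valued progressively measurable processes of a Brownian motion $W$. Moreover, such a $\xi$ can be approximated in the norm $\mathbb{E}^G[|\cdot|]$ by bounded Lipschitz functions of finitely many values of the path.

\section{The generator of a periodic equation}

It is essential for what follows that the next estimate depends on $a$ only through $K$.

\begin{proposition}\label{Prop-eff}
For each $a\in\mathcal{A}_K$ there is a unique set $\Sigma(a)\in\mathcal{K}$ such that
\begin{equation}
d_H\big(V_T(a;s,x),\Sigma(a)\big)\leq C/T\qquad\text{for all }s\geq0,\ x\in\R^d,\ T>0. \label{rate}
\end{equation}
Here $C=C(d,K)$. Every $c\in\Sigma(a)$ satisfies $K^{-1}I\leq c\leq KI$.
\end{proposition}

\begin{proof}
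Fix $M$ with $|M|=1$ and put $L=\sqrt d\,K$, so that $|a:M|\leq L$. For $s\leq S$ let
\[
v_S(s,x)=\max_{P\in\Sol(a;s,x)}\tfrac12E_P[M:\qv{X}_S].
\]
This function is upper semicontinuous and periodic in $x$. By (S2), for every stopping time $\rho$ with values in $[s,S]$,
\begin{equation}
v_S(s,x)=\max_{P\in\Sol(a;s,x)}E_P\big[\tfrac12M:\qv{X}_\rho+v_S(\rho,X_\rho)\big]. \label{DPP}
\end{equation}

We first bound the oscillation of $v_S(s,\cdot)$. Suppose $s+1\leq S$. Let $l$ and $h$ be the infimum and the supremum of $v_S(s+1,\cdot)$, and let $m=(l+h)/2$. By (\ref{DPP}) we have $l-L\leq v_S\leq h+L$ on $[s,s+1]\times\R^d$. One of the sets $\{v_S\geq m\}$, $\{v_S\leq m\}$ fills at least half of $[s,s+1]\times[0,1]^d$, and hence of each spatial translate of this cube. Given $x$, choose inside that set a compact $F$ as in (S3). Apply (\ref{DPP}) at the minimum of $s+1$ and the hitting time of $F$. In the first case we obtain, for all $x$,
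\[
l+\tfrac p2(h-l)-2L\leq v_S(s,x)\leq h+L,
\]
and in the second case
\[
l-L\leq v_S(s,x)\leq h-\tfrac p2(h-l)+2L.
\]
Thus $\mathrm{osc}\,v_S(s,\cdot)\leq(1-p/2)\,\mathrm{osc}\,v_S(s+1,\cdot)+3L$. The oscillation is at most $2L$ when $S-s\leq1$, so it never exceeds $6L/p$.

For integers $n$ let $h_n$ and $l_n$ be the supremum and the infimum of $v_n(0,\cdot)$. By (\ref{DPP}) and the periodicity in time, $(h_n)$ is subadditive and $(l_n)$ is superadditive. Their difference is bounded, so $h_n/n$ and $l_n/n$ have a common limit $G_a(M)$, and $l_n\leq nG_a(M)\leq h_n$. Discarding at most two incomplete unit intervals, we get
\[
|v_{s+T}(s,x)-TG_a(M)|\leq C(d,K)\qquad\text{for all }s,x,T.
\]
Extend $G_a$ by positive homogeneity. It is a limit of the generators of the sets $V_T(a;0,0)$, which lie between $K^{-1}I$ and $KI$. So it is the generator of a set $\Sigma(a)$ with the same bounds, and (\ref{rate}) follows from (\ref{support}).
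\end{proof}

\begin{definition}
We call $\Sigma(a)$ the \textbf{effective set} of $a$, and $G_a$ its \textbf{effective generator}.
\end{definition}

\begin{remark}\label{Rem-scale}
A constant coefficient $c$ has the effective set $\{c\}$. For an integer $N\geq1$ put $a^N(t,x)=a(N^2t,Nx)$. By scaling, $\Sigma(a^N)=\Sigma(a)$, and (\ref{rate}) holds for $a^N$ with $C/(N^2T)$ on the right. If $\lambda=m/n$ is a positive rational, then $\lambda a(mnt,nx)$ is periodic and has the effective set $\lambda\Sigma(a)$.
\end{remark}

The effective set is upper semicontinuous in $a$.

\begin{lemma}\label{Lem-usc}
Let $a_n\to a$ in $\mathcal{A}_K$. If $c_n\in\Sigma(a_n)$ and $c_n\to c$, then $c\in\Sigma(a)$.
\end{lemma}

\begin{proof}
We may assume that $a_n\to a$ a.e. Fix $T$. By (\ref{rate}) there is $P_n\in\Sol(a_n;0,0)$ with $|T^{-1}E_{P_n}[\qv{X}_T]-c_n|\leq C/T$. By (S1), a limit point of $(P_n)$ gives an element of $V_T(a;0,0)$ within $C/T$ of $c$. Hence $c$ is within $2C/T$ of $\Sigma(a)$, for every $T$.
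\end{proof}

\section{Layered media}

We denote the fractional part of $y$ by $\{y\}$.

\subsection{Layers in time}

\begin{definition}
For $a_1,a_2\in\mathcal{A}_K$ and an even integer $N$, let $\mathcal{T}_N(a_1,a_2)$ be equal to $a_1^N$ where $\{t\}<1/2$ and to $a_2^N$ elsewhere.
\end{definition}

\begin{lemma}\label{Lem-time}
With $C=C(d,K)$ we have
\begin{align}
d_H\Big(\Sigma(\mathcal{T}_N(a_1,a_2)),\ \tfrac12\Sigma(a_1)+\tfrac12\Sigma(a_2)\Big)&\leq CN^{-2}, \label{time1}\\
\|\mathcal{T}_N(a_1,a_2)-\mathcal{T}_N(a_1',a_2')\|_{L^1}&=\tfrac12\|a_1-a_1'\|_{L^1}+\tfrac12\|a_2-a_2'\|_{L^1}. \label{time2}
\end{align}
\end{lemma}

\begin{proof}
On each half period the solutions for $\mathcal{T}_N(a_1,a_2)$ are those for $a_j^N$, with $j=1$ or $2$. Let $|M|=1$. By Remark \ref{Rem-scale}, the maximal expected increment of $\frac12M:\qv{X}$ over this half period is $\frac12G_{a_j}(M)+O(N^{-2})$, from any starting point. Adding these values by (\ref{DPP}) gives (\ref{time1}). Each half period contains a whole number of periods of $a_j^N$, which gives (\ref{time2}).
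\end{proof}

\subsection{Layers in space}

For $1\leq i\leq d$, $\kappa\geq0$ and $B\in\Sym^d_+$ we introduce the map
\begin{equation}
F_{i,\kappa,B}(c)=\frac{c+c_{ii}B}{1+\kappa c_{ii}},\qquad c\in\Sym^d_+. \label{F}
\end{equation}
It is linear--fractional with a positive denominator. Hence it maps segments onto segments and $\mathcal{K}$ into $\mathcal{K}$, and it commutes with taking convex hulls.

\begin{definition}
Let $\kappa>0$, let $B$ be positive definite, and put $\theta=1/(1+B_{ii})$. For a periodic coefficient $a$, let $\mathcal{L}_N^{i,\kappa,B}a$ be equal to $a^N$ where $\{x_i\}<\theta$ and to the constant $B/\kappa$ elsewhere.
\end{definition}

\begin{lemma}\label{Lem-space}
Suppose that $B/\kappa$ is $K$--elliptic. There is $C=C(d,K,\kappa,B)$ such that, for all $a,a'\in\mathcal{A}_K$ and all $N$,
\begin{align}
d_H\Big(\Sigma(\mathcal{L}_N^{i,\kappa,B}a),\ F_{i,\kappa,B}(\Sigma(a))\Big)&\leq CN^{-1/4}, \label{space1}\\
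\|\mathcal{L}_N^{i,\kappa,B}a-\mathcal{L}_N^{i,\kappa,B}a'\|_{L^1}&\leq(\theta+N^{-1})\|a-a'\|_{L^1}. \label{space2}
\end{align}
\end{lemma}

\begin{proof}
The interval $[0,\theta)$ is covered by at most $\theta N+1$ periods of $a^N$, which gives (\ref{space2}). In proving (\ref{space1}) we may assume $N\geq4K^2$. Write $\tilde a=\mathcal{L}_N^{i,\kappa,B}a$ and $F=F_{i,\kappa,B}$.

\emph{Step 1: a corrector.} Fix $|M|=1$ and set
\[
\gamma=\tfrac12\max_{c\in\Sigma(a)}F(c):M,\qquad m_1=B:M-2\kappa\gamma,\qquad m_2=-m_1/B_{ii}.
\]
Let $M_j=M+m_je_i\otimes e_i$. These quantities are bounded by $C$. From the identity
\[
c:M_1-2\gamma=(1+\kappa c_{ii})\big(F(c):M-2\gamma\big)
\]
and from $B:M_2=B:M-m_1=2\kappa\gamma$ we obtain
\begin{equation}
G_a(M_1)=\gamma,\qquad\tfrac12(B/\kappa):M_2=\gamma. \label{cell}
\end{equation}
Since $\theta m_1+(1-\theta)m_2=0$, there is a $1$--periodic $\chi\in C^{1,1}(\R)$ with $\chi''=m_1$ on $(0,\theta)$ and $\chi''=m_2$ on $(\theta,1)$. Put $u(x)=\frac12x\cdot Mx+\chi(x_i)$. For $P\in\Sol(\tilde a;s,x)$, the It\^{o}--Tanaka formula gives
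\begin{equation}
E_P[u(X_t)]-u(x)=\tfrac12E_P\int_s^t\tilde a(r,X_r):D^2u(X_r)\,dr, \label{ItoT}
\end{equation}
and $D^2u$ equals $M_1$ or $M_2$ according to the layer.

\emph{Step 2: one short time step.} Put $h=N^{-1}$ and $\delta=N^{-1/4}$. Let $Z_\delta$ be the set of $x$ such that $x_i$ is within $\delta$ of $\mathbb{Z}\cup(\theta+\mathbb{Z})$. For any solution with a $K$--elliptic coefficient, the maximal inequality gives
\begin{equation}
P\Big(\sup_{s\leq t\leq s+h}|X^i_t-x_i|\geq\delta\Big)\leq Kh/\delta^2=KN^{-1/2}\leq\tfrac12. \label{exit}
\end{equation}
Suppose that $x\notin Z_\delta$ lies in a layer of type $j$. Let $a'$ be the coefficient used in this layer, that is $a^N$ if $j=1$ and $B/\kappa$ if $j=2$. By (S2), each element of $\Sol(\tilde a;s,x)$ agrees with an element of $\Sol(a';s,x)$ up to the exit from the layer or the time $s+h$, whichever comes first, and conversely. By (\ref{ItoT}) and (\ref{exit}), the quantity $E[u(X_{s+h})]-u(x)$ under the former differs from $\frac12E[M_j:\qv{X}_{s+h}]$ under the latter by at most $ChN^{-1/2}$. The maximum of the second quantity is $h\gamma+O(N^{-2})$, by (\ref{cell}) and Remark \ref{Rem-scale}. For $x\in Z_\delta$ we only use that (\ref{ItoT}) is $O(h)$. Altogether, for all $(s,x)$,
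\begin{equation}
\Big|\max_{P\in\Sol(\tilde a;s,x)}E_P[u(X_{s+h})]-u(x)-h\gamma\Big|\leq Ch\big(N^{-1/2}+\mathbf{1}_{Z_\delta}(x)\big). \label{step}
\end{equation}

\emph{Step 3: the time spent near the interfaces.} Let $\psi(x_i)$ be periodic, of class $C^{1,1}$, with $\psi''$ equal to $\mathbf{1}_{Z_{2\delta}}$ minus its mean. This mean is at most $8\delta$. Applying the It\^{o}--Tanaka formula to $\psi$ and using ellipticity, we get $E_P\int_0^T\mathbf{1}_{Z_{2\delta}}(X_t)dt\leq C(\delta T+1)$ for all $P\in\Sol(\tilde a;0,0)$. By (\ref{exit}), a step which starts in $Z_\delta$ stays in $Z_{2\delta}$ with conditional probability at least $1/2$. Hence, for $T=nh$,
\begin{equation}
h\sum_{k<n}P(X_{kh}\in Z_\delta)\leq C(\delta T+1). \label{count}
\end{equation}

We now add the inequalities (\ref{step}) over $n$ steps. Conditioning gives an upper bound for every solution, and pasting maximizers gives the matching lower bound for one solution. With (\ref{count}) this yields
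\[
\Big|\max_{P\in\Sol(\tilde a;0,0)}E_P[u(X_T)]-u(0)-\gamma T\Big|\leq C(N^{-1/4}T+1).
\]
Since $\chi$ is bounded, dividing by $T$ and letting $T\to\infty$ gives $|G_{\tilde a}(M)-\gamma|\leq CN^{-1/4}$. This is (\ref{space1}).
\end{proof}

\section{A stochastic differential equation without uniqueness}

Let $d\geq2$. For $\eta\geq0$ we set
\[
B_0=\eta I,\qquad B_1=3e_1\otimes e_1+\eta I,\qquad B_2=3e_2\otimes e_2+\eta I,
\]
and we consider the two maps
\[
\Phi_1=F_{2,10,B_0}\circ F_{1,1,B_1},\qquad\Phi_2=F_{1,10,B_0}\circ F_{2,1,B_2}.
\]
Write $\pi(c)=(c_{11},c_{22})=(\alpha,\beta)$. By (\ref{F}), $\pi(\Phi_j(c))$ is a continuous function of $(\eta,\alpha,\beta)\in[0,\infty)^3$. For $\eta=0$ it is given by
\begin{equation}
\pi(\Phi_1(c))=\frac{(4\alpha,\ \beta)}{1+\alpha+10\beta},\qquad\pi(\Phi_2(c))=\frac{(\alpha,\ 4\beta)}{1+10\alpha+\beta}. \label{compete}
\end{equation}
So $\Phi_1$ accelerates the first coordinate unless the second one is fast, and $\Phi_2$ does the opposite. The average of the two maps preserves each of the rectangles
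\[
Q^+=[\tfrac12,2]\times[0,\tfrac1{20}],\qquad Q^-=[0,\tfrac1{20}]\times[\tfrac12,2],
\]
with room to spare.

\begin{lemma}\label{Lem-bistable}
There is $\eta>0$ such that, whenever $c,c'\in\Sym^d_+$ and $\pi(c),\pi(c')\in Q^+$,
\[
\pi\big(\tfrac12\Phi_1(c)+\tfrac12\Phi_2(c')\big)\in[0.52,1.5]\times[0,0.04].
\]
The same holds for $Q^-$, with the two coordinates exchanged.
\end{lemma}

\begin{proof}
Let first $\eta=0$. On $Q^+$, formula (\ref{compete}) gives
\[
\pi(\Phi_1(c))\in[1,\tfrac83]\times[0,\tfrac1{30}],\qquad\pi(\Phi_2(c'))\in[\tfrac1{13},\tfrac1{10}]\times[0,\tfrac1{30}].
\]
The average lies in $[\frac7{13},\frac{83}{60}]\times[0,\frac1{30}]$. The claim for small $\eta>0$ follows by uniform continuity. Exchanging the indices $1$ and $2$ exchanges $\Phi_1$ and $\Phi_2$, which gives the claim for $Q^-$.
\end{proof}

We fix this $\eta$. Let $b^+$ and $b^-$ be positive definite diagonal matrices with $\pi(b^\pm)\in Q^\pm$. Fix $K$ so large that $b^+$, $b^-$ and the three matrices
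\[
\mathcal{D}=\{B_1,\ B_2,\ B_0/10\}
\]
are $K$--elliptic. For an even integer $N\geq6$ we define a mapping $\Lambda:\mathcal{A}_K\to\mathcal{A}_K$ by
\[
\Lambda a=\mathcal{T}_N\Big(\mathcal{L}_N^{2,10,B_0}\mathcal{L}_N^{1,1,B_1}a,\ \ \mathcal{L}_N^{1,10,B_0}\mathcal{L}_N^{2,1,B_2}a\Big).
\]
The maps (\ref{F}) are Lipschitz on bounded subsets of $\Sym^d_+$. Therefore Lemmas \ref{Lem-time} and \ref{Lem-space} give
\[
d_H\Big(\Sigma(\Lambda a),\ \tfrac12\Phi_1(\Sigma(a))+\tfrac12\Phi_2(\Sigma(a))\Big)\leq CN^{-1/4},
\]
with $C$ independent of $a\in\mathcal{A}_K$ and of $N$. We fix $N$ such that the right side is less than $0.01$. By Lemma \ref{Lem-bistable}, for each choice of sign,
\begin{equation}
\pi(\Sigma(a))\subset Q^\pm\quad\Longrightarrow\quad\pi(\Sigma(\Lambda a))\subset Q^\pm. \label{invariant}
\end{equation}

On the other hand, $\theta<1/4$ for the layers made with $B_1$ and $B_2$. So (\ref{time2}) and (\ref{space2}) give
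\[
\|\Lambda a-\Lambda a'\|_{L^1}\leq(\tfrac14+\tfrac1N)(1+\tfrac1N)\|a-a'\|_{L^1}\leq\tfrac12\|a-a'\|_{L^1}.
\]
The space $\mathcal{A}_K$, taken modulo null sets, is complete. Hence $\Lambda$ has a unique fixed point $a_*$, and both sequences $\Lambda^kb^+$ and $\Lambda^kb^-$ converge to it. The same computation shows that $\Lambda$ at least halves $\|\mathrm{dist}(a,\mathcal{D})\|_{L^1}$, so $a_*$ can be taken with values in $\mathcal{D}$.

By (\ref{invariant}) we have $\pi(\Sigma(\Lambda^kb^\pm))\subset Q^\pm$ for all $k$. By Lemma \ref{Lem-usc}, the set $\pi(\Sigma(a_*))$ meets both $Q^+$ and $Q^-$. Finally, (\ref{rate}) shows that for large $T$ none of the sets $V_T(a_*;s,x)$ is a single point. We have proved

\begin{theorem}\label{Thm-plane}
Let $d\geq2$. There is a periodic elliptic coefficient $a_*$, whose values are three diagonal matrices, such that $\Sigma(a_*)$ contains matrices $c^+$ and $c^-$ with $c^+_{11}\geq1/2$ and $c^-_{11}\leq1/20$. For this coefficient, equation (\ref{SDE}) has more than one solution in law from every starting point $(s,x)$. In particular, weak uniqueness fails for uniformly elliptic time--dependent equations in the plane.
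\end{theorem}

The same example shows that a linear parabolic equation in two space variables does not determine the limit of its smooth approximations.

\begin{corollary}
Let $d\geq2$. There are $T>0$ and two sequences of smooth coefficients $a_k^\pm\in\mathcal{A}_K$, both converging a.e. to $a_*$, such that the solutions with quadratic growth of
\[
\partial_tu_k^\pm+\tfrac12a_k^\pm:D^2u_k^\pm=0,\qquad u_k^\pm(T,x)=x_1^2,
\]
satisfy $u_k^+(0,0)-u_k^-(0,0)\geq T/4$ for all $k$.
\end{corollary}

\begin{proof}
Let $a_k^\pm$ be a mollification of $\Lambda^kb^\pm$ at $L^1$ distance at most $2^{-k}$. Then $a_k^\pm\to a_*$ a.e. By Lemma \ref{Lem-usc} we can take the mollification so fine that $c_{11}\geq0.49$ on $\Sigma(a_k^+)$ and $c_{11}\leq0.06$ on $\Sigma(a_k^-)$. We have $u_k^\pm(0,0)=E[\qv{X^1}_T]$ for the corresponding diffusion. It remains to choose $T$ with $C/T\leq0.09$ in (\ref{rate}).
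\end{proof}

\begin{remark}
A $g$--expectation is determined by its generator, and by \cite{CHMP} every suitably dominated filtration--consistent expectation on Wiener space is of this form. Theorem \ref{Thm-plane} shows that a generator does not have this power in the $G$--framework, already in the plane. Two different linear expectations, dominated by the same nondegenerate $G$--expectation, can share the generator $\frac12a_*(t,x):M$.
\end{remark}

\section{The set of effective generators}

Let $d\geq2$, and let $\mathcal{R}$ be the closure in $\mathcal{K}$ of the family of all sets $\Sigma(a)$, with $a$ periodic and elliptic. The ellipticity constant is now free. Remark \ref{Rem-scale} and Lemmas \ref{Lem-time} and \ref{Lem-space} show that $\mathcal{R}$ contains all single points and is stable under the operations
\[
\Sigma\mapsto\lambda\Sigma,\qquad(\Sigma,\Sigma')\mapsto\Sigma+\Sigma',\qquad\Sigma\mapsto F_{i,\kappa,B}(\Sigma).
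\]
Here all $\lambda\geq0$, $\kappa\geq0$ and $B\in\Sym^d_+$ are allowed, because $\mathcal{R}$ is closed and the operations are jointly continuous in the sets and the parameters. For an interval $J$ and a matrix $b$ we write $Jb=\{rb:r\in J\}$.

\begin{lemma}\label{Lem-segment}
For each $b\in\Sym^d_+$ we have $[0,1]b\in\mathcal{R}$.
\end{lemma}

\begin{proof}
As $\lambda\downarrow0$, the map $\lambda F_{1,0,b/\lambda}(c)=\lambda c+c_{11}b$ converges locally uniformly to $c_{11}b$. Hence
\begin{equation}
\Sigma\in\mathcal{R},\quad b\in\Sym^d_+\quad\Longrightarrow\quad\{c_{11}b:c\in\Sigma\}\in\mathcal{R}. \label{copy}
\end{equation}
Call $r>1$ admissible if $[1,r]b\in\mathcal{R}$ for all $b\in\Sym^d_+$. By (\ref{copy}) and Theorem \ref{Thm-plane}, some $r\geq10$ is admissible.

Suppose that $r$ is admissible. Then $\Sigma=[1,r]e_1\otimes e_1+[1,r]e_2\otimes e_2$ belongs to $\mathcal{R}$. As $\kappa\to\infty$, the map $\kappa F_{2,\kappa,0}(c)$ converges to $c/c_{22}$ uniformly on $\Sigma$. So $\{c/c_{22}:c\in\Sigma\}\in\mathcal{R}$. On this set the first diagonal entry ranges over $[1/r,r]$, and (\ref{copy}) shows that $r^2$ is admissible.

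Thus $[1/r,1]b\in\mathcal{R}$ for arbitrarily large $r$, and we let $r\to\infty$.
\end{proof}

Sums of segments are centrally symmetric. To reach all convex sets we use (\ref{F}) once more, to turn the far end of a long segment into a new vertex.

\begin{theorem}\label{Thm-dense}
If $d\geq2$, then $\mathcal{R}=\mathcal{K}$. That is, for each generator $G$ and each $\varepsilon>0$ there is a periodic elliptic coefficient $a$ with
\[
|G_a(M)-G(M)|\leq\varepsilon|M|,\qquad M\in\Sym^d.
\]
\end{theorem}

\begin{proof}
The polytopes $\mathrm{conv}\{b^1,\dots,b^m\}$, where the $b^j$ are positive definite and $b^1_{11}<\dots<b^m_{11}$, are dense in $\mathcal{K}$. We prove by induction on $m$ that they belong to $\mathcal{R}$. The case $m=1$ is clear.

Let $m\geq2$, $\kappa=1/b^m_{11}$ and $F=F_{1,\kappa,0}$. For $j<m$ put
\[
c^j=\frac{b^j}{1-\kappa b^j_{11}}.
\]
These matrices are positive definite, their first diagonal entries increase with $j$, and $F(c^j)=b^j$. By the induction hypothesis and Lemma \ref{Lem-segment}, for every $L>0$ the set
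\[
F\big(\mathrm{conv}\{c^1,\dots,c^{m-1}\}+[0,L]b^m\big)=\mathrm{conv}\{b^j,\ F(c^j+Lb^m):j<m\}
\]
belongs to $\mathcal{R}$. As $L\to\infty$ we have $F(c^j+Lb^m)\to b^m/(\kappa b^m_{11})=b^m$. Hence $\mathrm{conv}\{b^1,\dots,b^m\}\in\mathcal{R}$.
\end{proof}

\section{$G$--Brownian motion as a limit}

We put $X^\lambda_t=\lambda^{-1/2}X_{\lambda t}$. The following invariance principle passes from the sets $V_T$ to functionals of the whole path.

\begin{proposition}\label{Prop-inv}
Let $a$ be locally elliptic, and let $\Sigma\in\mathcal{K}$ have the generator $G$. Let $0=t_0<t_1<\cdots$ tend to infinity, put $\tau_k=t_{k+1}-t_k$, and let $K_k\geq1$ be such that $a\leq K_kI$ on $[t_k,t_{k+1})\times\R^d$. Assume that, as $k\to\infty$,
\[
\varepsilon_k:=\sup_xd_H\big(V_{\tau_k}(a;t_k,x),\Sigma\big)\to0,\qquad K_k^2\tau_k/t_{k+1}\to0.
\]
Then $\mathbb{E}^a[\xi(X^\lambda)]\to\mathbb{E}^G[\xi]$ as $\lambda\to\infty$, for every bounded continuous $\xi$.
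\end{proposition}

\begin{proof}
The assumptions imply $t_{k+1}/t_k\to1$ and, for each $T$,
\begin{equation}
\sum_{t_k\leq\lambda T}\varepsilon_k\tau_k=o(\lambda),\qquad\sum_{t_k\leq\lambda T}K_k^2\tau_k^2=o(\lambda^2). \label{sums}
\end{equation}

\emph{The upper bound.} Let $P\in\Sol(a;0,0)$. By (S2), the matrix
\[
\beta_k=\tau_k^{-1}E_P[\qv{X}_{t_{k+1}}-\qv{X}_{t_k}\,|\,\mathcal{F}_{t_k}]
\]
is within $\varepsilon_k$ of its projection $\hat\beta_k$ on $\Sigma$. Let $A$ be the adapted process with $A_0=0$ and derivative $\hat\beta_k$ on $(t_k,t_{k+1})$, and put $A^\lambda_t=\lambda^{-1}A_{\lambda t}$. The variables $\qv{X}_{t_{k+1}}-\qv{X}_{t_k}-\tau_k\beta_k$ are martingale differences, bounded by $2\sqrt d\,K_k\tau_k$. The variation of $\qv{X}-A$ inside the $k$th interval is $O(K_k\tau_k)$. By Doob's inequality and (\ref{sums}),
\begin{equation}
E_P\Big[\sup_{t\leq T}|\qv{X^\lambda}_t-A^\lambda_t|^2\Big]\to0,\qquad\text{uniformly in }P. \label{bracket}
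\end{equation}

The processes $A^\lambda$ are uniformly Lipschitz. Hence, along any sequences $\lambda_n\to\infty$ and $P_n\in\Sol(a;0,0)$, the pairs $(X^{\lambda_n},A^{\lambda_n})$ are tight \cite[Theorem VI.4.13]{JS}. The fourth moments of $X^{\lambda_n}_t$ are bounded, by (\ref{bracket}) and the Burkholder--Davis--Gundy inequality. For any limit $(Y,A)$, the processes $Y$ and $Y\otimes Y-A$ are therefore continuous martingales in the filtration of the pair. Since $\Sigma$ is closed and convex, $A$ has its derivative in $\Sigma$. Thus every limit law of $X^{\lambda_n}$ belongs to $\mathcal{P}_\Sigma$, and (\ref{repr}) gives
\[
\limsup_{\lambda\to\infty}\mathbb{E}^a[\xi(X^\lambda)]\leq\mathbb{E}^G[\xi].
\]

\emph{The lower bound.} Fix $\varepsilon>0$. Choose $\xi'=\phi(X_{s_1},\dots,X_{s_m})$, with $0=s_0<s_1<\dots<s_m$ and $\phi$ bounded and Lipschitz, such that $\mathbb{E}^G[|\xi-\xi'|]\leq\varepsilon$. Given a finite set $\Sigma_0\subset\Sigma$, define $\phi_m=\phi$ and
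\[
\phi_{j-1}(y_1,\dots,y_{j-1})=\max_{b\in\Sigma_0}E\big[\phi_j(y_1,\dots,y_{j-1},y_{j-1}+Z_{j,b})\big],
\]
where $y_0=0$ and $Z_{j,b}$ has the law $N(0,(s_j-s_{j-1})b)$. These functions are bounded and Lipschitz. Let $b_j(y_1,\dots,y_{j-1})$ be a Borel maximizer.

By backward induction, the number $\phi_0$ dominates the value in (\ref{repr}) of every $\Sigma_0$--valued control which is constant on the intervals $(s_{j-1},s_j]$. Every control can be approximated in $L^2$ by step controls with finitely many values in $\Sigma$. So, after adding points to the grid and enlarging $\Sigma_0$, we may assume that $\phi_0\geq\mathbb{E}^G[\xi']-\varepsilon$.

For $b\in\Sigma_0$ and each $k$, (S2) provides a Borel kernel $P^{k,b}_x\in\Sol(a;t_k,x)$ under which $\tau_k^{-1}E[\qv{X}_{t_{k+1}}]$ is within $\varepsilon_k$ of $b$. Let $\sigma_j$ be the first of the times $t_k$ with $t_k\geq\lambda s_j$, and put $Y_j=\lambda^{-1/2}X_{\sigma_j}$. We construct $P_\lambda\in\Sol(a;0,0)$ by pasting. Between $\sigma_{j-1}$ and $\sigma_j$ we use the kernels $P^{k,b}$ with $b=b_j(Y_1,\dots,Y_{j-1})$. After $\sigma_m$ we continue with any solution.

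Conditionally on $\mathcal{F}_{\sigma_{j-1}}$, the argument for the upper bound applies on $[\sigma_{j-1},\sigma_j]$ with $b$ in place of $\hat\beta_k$, uniformly in the starting point. By L\'{e}vy's characterization, the conditional law of $Y_j-Y_{j-1}$ converges to that of $Z_{j,b}$, in the bounded Lipschitz metric and uniformly in the past. Consequently
\[
E_{P_\lambda}[\phi_j(Y_1,\dots,Y_j)\,|\,\mathcal{F}_{\sigma_{j-1}}]=\phi_{j-1}(Y_1,\dots,Y_{j-1})+o(1)
\]
uniformly. Also $E_{P_\lambda}[|Y_j-X^\lambda_{s_j}|^2]\to0$ by (\ref{sums}). Therefore $E_{P_\lambda}[\xi'(X^\lambda)]\to\phi_0$.

By the first part, the laws of $X^\lambda$ under $P_\lambda$ are tight along every sequence $\lambda\to\infty$, and each limit $Q$ lies in $\mathcal{P}_\Sigma$. For such a limit,
\[
E_Q[\xi]\geq\phi_0-\varepsilon\geq\mathbb{E}^G[\xi]-3\varepsilon.
\]
Since $\varepsilon$ is arbitrary, this proves the lower bound.
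\end{proof}

For a periodic elliptic coefficient we take $t_k=k^2$ and use (\ref{rate}). This gives

\begin{theorem}\label{Thm-per}
Let $d\geq1$ and let $a$ be periodic and elliptic. Then, for every bounded continuous $\xi$,
\[
\lim_{\lambda\to\infty}\mathbb{E}^a[\xi(X^\lambda)]=\mathbb{E}^{G_a}[\xi].
\]
\end{theorem}

We now come to the main result.

\begin{theorem}\label{Thm-main}
Let $d\geq2$ and let $G$ be any generator on $\Sym^d$. There is a locally elliptic coefficient $a$ such that
\[
\lim_{\lambda\to\infty}\mathbb{E}^a[\xi(X^\lambda)]=\mathbb{E}^G[\xi]
\]
for every bounded continuous $\xi$. If $d=1$, such a coefficient can exist only when $G$ is linear.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set associated with $G$. By Theorem \ref{Thm-dense} there are periodic coefficients $a_j$, say $L_j$--elliptic, with $d_H(\Sigma(a_j),\Sigma)\leq1/j$. Replacing $a_j$ by $a_j^N$ with $N$ large, we may assume by Remark \ref{Rem-scale} that
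\[
d_H\big(V_1(a_j;s,x),\Sigma\big)\leq2/j\qquad\text{for all }(s,x).
\]
Choose integers $j(k)\to\infty$ so slowly that $L_{j(k)}^2/(k+1)\to0$, and set $a=a_{j(k)}$ on $[k,k+1)\times\R^d$. Proposition \ref{Prop-inv} applies with $t_k=k$.

If $d=1$, the solution of (\ref{SDE}) is unique in law \cite[Exercise 7.3.3]{SV}. Then $\mathbb{E}^a$ is linear, and so is any limit.
\end{proof}

\begin{remark}
The one--dimensional $G$--Brownian motion of \cite{Peng06}, with $G(\alpha)=\frac12(\alpha^+-\sigma_0^2\alpha^-)$ and $\sigma_0<1$, is thus not the limit of a scalar equation. It is the limit of the first coordinate of a planar one: apply Theorem \ref{Thm-main} with $\Sigma=[\sigma_0^2,1]I$.
\end{remark}

\begin{remark}
The ellipticity constant of the coefficient in Theorem \ref{Thm-main} is allowed to deteriorate as $t\to\infty$. With a constant valid for all times, Theorems \ref{Thm-dense} and \ref{Thm-per} give a dense family of generators. We do not know which generators are exactly of the form $G_a$, nor the smallest ellipticity ratio for which uniqueness fails.
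\end{remark}

\section{Appendix}

We recall why (S1) holds. Krylov's estimate \cite[Chapter 2]{Kr80} states that, for a $K$--elliptic $a$, for $P\in\Sol(a;s,x)$ and for Borel $f\geq0$,
\begin{equation}
E_P\int_s^Tf(t,X_t)\,dt\leq C(d,K,T)\,\|f\|_{L^{d+1}([0,T]\times\R^d)}. \label{Krylov}
\end{equation}
In particular, a change of $a$ on a null set has no effect on $\Sol(a;s,x)$.

Let $a_n$, $(s_n,x_n)$ and $P_n$ be as in (S1). Tightness and the moment bounds follow from the Burkholder--Davis--Gundy inequality. Let $P$ be the limit of a subsequence. Estimate (\ref{Krylov}) passes to $P$ for continuous $f$ with compact support, and therefore holds under $P$ for all Borel $f\geq0$.

Choose a continuous $K$--elliptic $\tilde a$ which is close to $a$ in $L^{d+1}$ on a large cylinder. By (\ref{Krylov}) and the moment bounds, $\int_{s_n}^T|a_n-\tilde a|(t,X_t)dt$ has a small $P_n$--expectation for large $n$. Likewise $\int_s^T|a-\tilde a|(t,X_t)dt$ has a small $P$--expectation. The integral of $\tilde a(t,X_t)$ is a continuous functional of the path. Hence the martingale identities for $X$ and $X\otimes X-\int a_n\,dt$, tested against bounded continuous functionals of the past, pass to the limit. This gives $P\in\Sol(a;s,x)$. Taking for $a_n$ mollifications of $a$ shows that this set is nonempty.

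\end{document}
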